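# A sandwich theorem for random graphs with given degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a uniformly random graph, or bipartite graph, with a prescribed degree sequence. Let $\sigma$ be the minimum over pairs $u,v$ (on the same side, in the bipartite case) of the expected number of neighbours of $u$ that are not neighbours of $v$. If $\sigma\gg\log n$, we sandwich $X$ between two graphs with independent edges whose edge probabilities are those of $X$ up to a factor $1+O(\sqrt{\log n/\sigma})$. This gives a two-sided sandwich for heavy-tailed and dense irregular degree sequences, answering questions of Gao and Ohapkin. It also proves the near-regular sandwich conjecture of Gao, Isaev and McKay, and gives the optimal order of the error in the Kim–Vu sandwich theorem. The proof is self-contained and uses no asymptotic enumeration.

## 1. Introduction

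### Previous results

Kim and Vu [KV] conjectured that, for $d\gg\log n$, the random $d$-regular graph can be coupled to lie between two binomial random graphs of density $(1\pm o(1))d/n$ with high probability. After progress in [DFRS, GIM1, KRRS, GIM2], this was proved by Behague, Il'kovič and Montgomery [BIM]. They ask how small the error can be.

Less is known for other degree sequences $\mathbf d$. Write $\delta$ and $\Delta$ for the minimum and maximum degree, and $J$ for the sum of the $\Delta$ largest degrees. The best results we know of are these.

* **Near-regular sequences.** Gao, Isaev and McKay [GIM1, Conjecture 4] conjectured the same sandwich when $d\gg\log n$ and all degrees are $d+o(d_*)$, where $d_*=\min(d,n-d)$. They proved it when $d=\Omega(n)$ [GIM0, GIM1], and when $d_*\gg\log^4n$ and $\Delta-\delta\ll d_*/\log n$ [GIM2]. It is left open in [BIM].
* **Irregular sequences.** Gao and Ohapkin [GO] proved a lower containment when $J=o(\|\mathbf d\|_1)$ and $\delta\gg\log n$. The true edge probabilities are then $(1+o(1))P_{uv}$, where $P_{uv}=d_ud_v/(\|\mathbf d\|_1+d_ud_v)$ [GO, Proposition 1.3]. Their embedded graph has edge probabilities $(1-o(1))(1-e^{-P_{uv}})$. They ask whether this loss can be avoided, and whether one can go beyond $J=o(\|\mathbf d\|_1)$ without knowing the edge probabilities. They leave the upper containment open.
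* **Biregular graphs.** For parts of sizes $n_1\le n_2$, Klimošová, Reiher, Ruciński and Šileikis [KRRS] proved a lower containment whose error has optimal order in part of its range. Their upper containment needs density $\Omega((\log n_2/n_1)^{1/4})$.

Random graphs with given degrees are also known to resemble independent-edge models in cut distance or on small sets of pairs [BH, CDS, IM, Me]. Those results do not give containment.

### New results

Let $H$ be either $K_n$ or a complete bipartite graph on $n$ vertices with both sides of size at least two. Call two distinct vertices *twins* if $H=K_n$ or they lie on the same side.

Let $X$ be uniform among the subgraphs of $H$ with a given realisable degree sequence $\mathbf d$. Write $X_e$ for the indicator of $e\in X$, and $N(v)$, $N[v]$ for open and closed neighbourhoods in $X$. Define
$$W_e=\mathbb P(e\in X),\qquad A_{uv}=|N(u)\setminus N[v]|,\qquad a_{uv}=\mathbb EA_{uv},\qquad \sigma=\min_{u,v\text{ twins}}a_{uv}.$$
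For a vector $p$, let $G(p)$ contain each edge $e$ of $H$ independently with probability $p_e$.

**Theorem 1.** *For every $K>0$ there is $C$ such that the following holds for all $H$ and $\mathbf d$. Suppose that*
$$\varepsilon:=C\sqrt{\log n/\sigma}\le1,$$
*and put $W^\pm_e=W_e\pm\varepsilon W_e(1-W_e)$. Then there is a coupling in which*
$$\mathbb P\big(G(W^-)\subseteq X\subseteq G(W^+)\big)\ge1-n^{-K}.$$
*Moreover, there are $x_v>0$ such that the $\beta$-model probabilities $p_{uv}=x_ux_v/(1+x_ux_v)$ satisfy $|W_e-p_e|\le\varepsilon p_e(1-p_e)$ for every $e$.*

The next two theorems have hypotheses on $\mathbf d$ alone.

**Theorem 2.** *Let $H=K_n$.*

*(a) Fix $\gamma>0$. If $J\le(\frac12-\gamma)\|\mathbf d\|_1$ and $\delta\gg\log n$, then $\sigma\ge\gamma\delta/3$. Thus Theorem 1 applies with $\varepsilon=O(\sqrt{\log n/\delta})$.*

*(b) The constant $\frac12$ is best possible. There are sequences with $J=(\frac12+o(1))\|\mathbf d\|_1$ and $\delta\sim n^{1/4}$ such that, for every fixed $c\in(0,1]$, no coupling has $G(cW)\subseteq X$ with high probability.*

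In particular, under the hypotheses of Gao and Ohapkin there is a coupling in which, with high probability,
$$G\big((1-o(1))P\big)\subseteq X\subseteq G\big(\min\{1,(1+o(1))P\}\big).$$
Part (a) answers both problems in [GO, Remark 1.9] and supplies the upper containment discussed in [GO, Remark 1.10]. Part (b) shows that [GO, Question 1.2] has a negative answer for unrestricted sequences, even when $\delta$ is polynomially large.

**Theorem 3.**

*(a) For $d$-regular graphs, $\sigma=d(n-1-d)/(n-1)$. If $\sigma\gg\log n$, the sandwich holds with densities*
$$p^\pm=\frac{d\pm C\sqrt{\sigma\log n}}{n-1},$$
*and this is optimal on both sides up to the value of $C$.*

*(b) The near-regular sandwich conjecture of Gao, Isaev and McKay is true.*

*(c) For biregular graphs of density $p$ with parts of sizes $n_1\le n_2$, we have $\sigma\ge p(1-p)n_1$. Thus Theorem 1 applies with $\varepsilon=o(1)$ whenever $p(1-p)n_1\gg\log n_2$.*

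Theorem 1 also covers the dense *tame* sequences of [BH], which are the expected degree sequences of $\beta$-models with probabilities bounded away from $0$ and $1$. For these, the joint law of any two pairs is asymptotically that of the $\beta$-model [IM, Section 5], so $\sigma=\Theta(n)$.

We do not claim that $\sigma\gg\log n$ is necessary for each individual sequence. We also do not find the best $C$, and the hitting-time conjecture of [BIM] remains open.

### Method

We hide a random set of pairs, about half of them edges, and reveal the rest of $X$. The sandwich follows if each hidden pair is still nearly a fair coin. Earlier upper containments obtain such estimates by counting alternating paths or by complex integration.

We show instead that the estimate improves itself: if all the conditional probabilities lie in $[\frac14,\frac34]$, then they are very likely close to $\frac12$. We can therefore maintain the estimate while information is revealed one pair at a time.

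Several ingredients have precedents. Sequential coupling goes back to [KV]. Studying $X$ jointly with a noisy copy is central to [BIM]. Random decompositions into alternating trails come from work on Markov chains [KTV, McQ], as does the resampling of two neighbourhoods [V].

### Conventions

Put $\ell=\log n$ and $\eta=\sqrt{\ell/\sigma}$. Since $\sigma\le n$, small $\eta$ forces $n$ to be large, and $\eta\ge n^{-1/2}$.

A statement holds *with overwhelming probability* (w.o.p.) if, for every $K$, it fails with probability at most $n^{-K}$ once $\eta$ is small enough in terms of $K$. Implied constants in the statement may depend on $K$ and on nothing else. A quantity is *negligible* if its absolute value is at most $n^{-K}$ in the same sense. We take union bounds over polynomially many events without comment.

Markov's inequality, applied to $(|R|-Ca)_+$, gives the following.

**Averaging.** If $|R|\le n^3$ always and $R=O(a)$ w.o.p., where $a\ge1/n$ is deterministic, then $\mathbb E[R\mid\mathcal F]=O(a)$ w.o.p. for any conditioning $\mathcal F$.

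## 2. Alternating trails

A *degree-conditioned law* is the law of a random subgraph with independent edges, of arbitrary probabilities, conditioned on its degree sequence. In this section the host may be any graph with at most $n^2$ edges.

Let $X,X'$ be independent samples from such a law. Colour $X\setminus X'$ red and $X'\setminus X$ blue, and fix a vertex set $U$. At each vertex outside $U$, match the red edges to the blue edges by a uniformly random bijection. Following matched edges splits $X\triangle X'$ into alternating trails. *Closed* trails avoid $U$. *Open* trails start and end in $U$ and do not visit $U$ in between.

Let $\mathcal T$ record $X\cap X'$, $X\triangle X'$ and the matchings, but not the colours. Each trail has two alternating colourings. Both the probability of $(X,X')$ and the number of possible matchings depend only on $X\cap X'$ and $X\triangle X'$. Hence:

**(T)** Given $\mathcal T$, the trails are coloured independently and uniformly, conditioned on the red and blue degrees being equal at each vertex of $U$.

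**Lemma 4 (concentration).** *Let $X$ have a degree-conditioned law, and let $u,v$ be vertices. Let $Z=\sum_i\phi_i(X)$, where each $\phi_i\in[0,1]$ depends on at most two edges, each meeting $\{u,v\}$, and no edge is used by two of the $\phi_i$. Then w.o.p.*
$$Z=\mathbb EZ+O\big(\sqrt{\ell\,\mathbb EZ}+\ell\big).$$

*Proof.* Take $U=\{u,v\}$, fix $\mathcal T$, and colour the trails independently.

We first show that the event conditioned on in (T) has probability at least $(2n^2+2)^{-4}$. Consider the vector of red minus blue degrees at $(u,v)$. An open trail contributes either zero, or a random sign times one of
$$(2,0),\quad(0,2),\quad(1,1),\quad(1,-1).$$
Let $z_1,\dots,z_4$ be the sums of the signs of these four types. The event is
$$z_3=-z_1-z_2,\qquad z_4=z_2-z_1.$$
It has an attainable solution $z$. For $i=1,2$, put $z_i'=0$ if $z_i$ is even and $z'_i=\operatorname{sign}z_i$ if $z_i$ is odd. Define $z'_3,z'_4$ by the two equations. Then $z'_i\equiv z_i\pmod2$ and $|z_i'|\le\min(2,|z_i|)$ for all $i$, so $z'$ is attainable. A sum of $m$ fair signs takes each attainable value in $[-2,2]$ with probability at least $1/(2m+2)$. This proves the bound.

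A trail has at most two edges meeting $U$, so each $\phi_i$ shares a trail with at most two others. The $\phi_i$ therefore split into three classes, each consisting of independent variables. By colour symmetry, $Z(X)$ and $Z(X')$ have the same mean $\mu$. Bernstein's inequality shows that w.o.p. both are $\mu+O(\sqrt{\mu\ell}+\ell)$, and hence
$$\sqrt{Z(X)}-\sqrt{Z(X')}=O(\sqrt\ell).$$
By the first part, this remains true w.o.p. after the conditioning in (T).

The original samples are independent. Fixing a suitable value of $X'$ thus gives a constant $b\ge0$ with $\sqrt Z=b+O(\sqrt\ell)$ w.o.p. Finally, $|\sqrt{\mathbb EZ}-b|\le\|\sqrt Z-b\|_2=O(\sqrt\ell)$, and the lemma follows. ∎

**Lemma 5 (smoothing).** *Let $X,X'$ be independent samples from a degree-conditioned law. Let $o$ be a vertex with neighbourhood $M$ in the host, and for $S\subseteq M$ put $T_S=\sum_{w\in S}X_{ow}$. Let $\mathcal C$ be the event that $X$ and $X'$ differ on fewer than $h$ edges at $o$. Then, for every integer $j$ and every $\alpha\in(0,1)$,*
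$$|\mathbb P(T_S=j-1)-\mathbb P(T_S=j)|\le\alpha\,\mathbb P(T_S\in\{j-1,j\})+\mathbb P(T_S\in\{j-1,j\},\,\mathcal C)+f(S),$$
*where $f\ge0$ has average at most $3e^{-\alpha^2h/32}$ over all $S\subseteq M$.*

*Proof.* Take $U=\{o\}$. An open trail of even length has one red end and one blue end. Among the open trails of odd length, equally many have two red ends and two blue ends. Match these two kinds by a uniformly random bijection. A *block* is an open trail of even length or a matched pair of odd ones.

The number of bijections is determined by $\mathcal T$. So by (T), given $\mathcal T$ and the uncoloured blocks, the blocks receive their two possible colourings independently and uniformly. This information also determines $\mathcal C$. Each block has two or four edges at $o$, half of them red.

Call a block *active* if it contains an odd number of edges $ow$ with $w\in S$. Recolouring an active block changes $T_S$ by exactly one. Suppose there are $L$ active blocks, and condition on the colours of the others. Then $T_S$ is a constant plus a $\operatorname{Bin}(L,\frac12)$ variable. With $b_L(i)=\binom Li2^{-L}$, we have
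$$b_L(i-1)+b_L(i)=2b_{L+1}(i),\qquad b_L(i-1)-b_L(i)=\frac{2i-L-1}{L+1}\cdot2b_{L+1}(i).$$
Applying Hoeffding's inequality when $|2i-L-1|>\alpha(L+1)$, we get for all $i$
$$|b_L(i-1)-b_L(i)|\le\alpha\big(b_L(i-1)+b_L(i)\big)+2e^{-\alpha^2L/2}.$$
Taking expectations gives the inequality of the lemma with
$$f(S)=\mathbb P(\mathcal C^c,\ L<h/16)+2e^{-\alpha^2h/32}.$$

Outside $\mathcal C$ there are at least $h/4$ blocks. For uniformly random $S$, they are active independently with probability $\frac12$. So the first term of $f$ has average at most $e^{-h/32}$. ∎

## 3. The joint law of a few edges

We return to the setting of Theorem 1. For twins $u,v$, let $\Gamma_{uv}$ be their common neighbourhood in $H$. Call $w\in\Gamma_{uv}$ *private* if $X_{uw}+X_{vw}=1$. We use the following immediate consequence of uniformity.

**Trades.** Condition on the sums $X_{uw}+X_{vw}$ for $w\in\Gamma_{uv}$, and on all edges not appearing in these sums. This determines $A_{uv}$ and $A_{vu}$, since $A_{uv}-A_{vu}=d_u-d_v$. The private vertices are then split uniformly at random, with $A_{uv}$ going to $u$ and $A_{vu}$ going to $v$.

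If $d_u\ge d_v$, trades give $W_{uw}\ge W_{vw}$ for $w\in\Gamma_{uv}$. Also $\sigma\le a_{vu}\le\sum_w\min(W_{vw},1-W_{uw})$. Each summand is at most both $\min(W_{uw},1-W_{uw})$ and $\min(W_{vw},1-W_{vw})$. Every vertex has a twin, so
$$\sum_{e\ni z}\min(W_e,1-W_e)\ge\sigma\qquad\text{for every vertex }z.\tag{1}$$

**Lemma 6.** *If $\eta$ is small enough, there are $x_v>0$ with the following properties. Put $p_{uv}=x_ux_v/(1+x_ux_v)$ and $c_e=p_e(1-p_e)$, and let $\mathbb Q$ be the law of $G(p)$.*

*(i) Every event $B$ determined by at most four edges has $\mathbb P(B)=(1+O(\eta))\mathbb Q(B)$.*

*(ii) For all $e$ and $z$, we have $c_e\ge n^{-3}$ and $\sum_{e\ni z}c_e\ge\sigma/3$.*

*Proof.* Fix an edge $e=zu$ of $H$. Let $v$ range over the other $H$-neighbours of $z$, all of which are twins of $u$. Put $\lambda_v=a_{uv}/a_{vu}\in[1/n,n]$. For $\theta>0$ define
$$Z_0=\sum_v\min(1,\theta/\lambda_v)(1-X_{zv}),\qquad Z_1=\sum_v\min(1,\lambda_v/\theta)X_{zv}.$$
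By continuity, choose $\theta=\theta_e$ so that $\mathbb EZ_0=\mathbb EZ_1=:\mu$. For each $v$ one of the two weights equals $1$, so (1) gives $2\mu\ge\sigma-1$. In particular $\mu\ge1$, which forces $n^{-2}\le\theta\le n^2$.

Let $B$ prescribe the values of at most three edges other than $e$, and suppose $zv$ is not one of them. Use a trade on $u,v$, conditioning also on the edges prescribed by $B$. If $z$ is private, it goes to $u$ or to $v$ with odds $(A_{uv}-O(1)):(A_{vu}-O(1))$. By Lemma 4 these odds are $(1+O(\eta))\lambda_v$ w.o.p. Thus, up to a negligible additive error,
$$\mathbb P(B,X_e=1,X_{zv}=0)=(1+O(\eta))\,\lambda_v\,\mathbb P(B,X_e=0,X_{zv}=1).$$

Multiply by $\min(1,\theta/\lambda_v)$ and sum over these $v$. Up to a negligible error, this gives
$$\mathbb E\big[1_BX_e(Z_0-O(1))\big]=(1+O(\eta))\,\theta\,\mathbb E\big[1_B(1-X_e)(Z_1-O(1))\big].$$
By Lemma 4, both $Z_0$ and $Z_1$ are $(1+O(\eta))\mu$ w.o.p. Hence, again up to a negligible error,
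$$\mathbb P(B,X_e=1)=(1+O(\eta))\,\theta_e\,\mathbb P(B,X_e=0).$$
By induction on the number of edges, every pattern $\zeta$ on at most four edges has probability
$$(1+O(\eta))\prod_e\frac{\theta_e^{\zeta_e}}{1+\theta_e}.\tag{2}$$
The additive errors are absorbed because each such product is at least $(2n^2)^{-4}$.

For a four-cycle $abcd$ in $H$, switching shows that its two alternating patterns are equally likely. So (2) gives
$$\theta_{ab}\theta_{cd}=(1+O(\eta))\,\theta_{bc}\theta_{da}.\tag{3}$$
We claim that there are $x_v>0$ with $x_ux_v=(1+O(\eta))\theta_{uv}$ for every edge $uv$ of $H$.

* If $H$ is bipartite, fix an edge $ab$. Put $x_u=\theta_{ub}$ on the side of $a$, and $x_v=\theta_{av}/\theta_{ab}$ on the side of $b$. Then apply (3).
* If $H=K_n$, put $x_u^2=\theta_{ua}\theta_{ub}/\theta_{ab}$ for some distinct $a,b\ne u$. By (3), changing $a,b$ changes this by a factor $1+O(\eta)$. To evaluate $x_ux_v$, take a third vertex $a$, and use the pair $v,a$ for $x_u$ and the pair $u,a$ for $x_v$.

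Now (i) follows from (2). Part (ii) follows from (i), (1) and the bounds on $\theta_e$. ∎

Two consequences of Lemma 6 are
$$W_e=p_e+O(\eta c_e),\qquad W_e(1-W_e)=(1+O(\eta))c_e,\tag{4}$$
$$a_{uv}=(1+O(\eta))\sum_{w\in\Gamma_{uv}}p_{uw}(1-p_{vw}),\qquad\frac{a_{uv}}{a_{vu}}=(1+O(\eta))\frac{x_u}{x_v}.\tag{5}$$
The $\mathbb Q$-probability of a graph depends only on its degrees. Therefore $\mathbb P$ is $\mathbb Q$ conditioned on the degree sequence being $\mathbf d$.

## 4. Hidden edges remain fair

Let $\tau_e,\rho_e$ be uniform on $[0,1]$, independent of each other and of $X$, under both $\mathbb P$ and $\mathbb Q$. Define the *view* $Y=Y^{t,s}$ by
$$Y_e=\begin{cases}?&\text{if }\tau_e>t,\\ *&\text{if }\tau_e\le t\text{ and }\rho_e\le\frac s2|X_e-p_e|,\\ X_e&\text{otherwise.}\end{cases}$$
We consider points $(t,s)$ on the *path* that runs straight from $(\frac12,1)$ to $(1,1)$ and then straight to $(1,\eta)$. Put $\eta_s=\eta/\sqrt s\le\sqrt\eta$. On the path,
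$$\mathbb Q(Y_e=*,X_e=i)=\frac{tsc_e}2\quad(i=0,1),\qquad\mathbb Q(Y_e=1)\ge\frac{p_e}4,\qquad\mathbb Q(Y_e=0)\ge\frac{1-p_e}4.\tag{6}$$

Under $\mathbb Q$, given $Y=y$, the edges are independent. They have probability $p_e$ if $y_e={?}$, probability $\frac12$ if $y_e=*$, and are fixed otherwise. Under $\mathbb P$, the law $\mu_y$ of $X$ given $Y=y$ is this product law conditioned on the degrees. It does not depend on $(t,s)$. Put $q_e(y)=\mu_y(X_e=1)$.

**Proposition 7.** *For each point $(t,s)$ of the path, w.o.p. every starred edge $e$ has $q_e(Y)=\frac12+O(\eta_s)$.*

We use the following counting fact. Suppose each of a family of events is determined by at most two edges meeting $\{u,v\}$ and by independent auxiliary randomness. Suppose that no edge or auxiliary variable is shared by two events. Let $N$ count the events that occur. Then
$$\mathbb E_{\mathbb Q}N=\Omega(s\sigma)\quad\Longrightarrow\quad N=(1+O(\eta_s))\,\mathbb E_{\mathbb Q}N\ \text{ w.o.p. under }\mathbb P.\tag{7}$$
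To see this, apply Lemma 6(i) to $\mathbb EN$, Lemma 4 to $\mathbb E[N\mid X]$, and Chernoff's inequality given $X$.

### Step 1. The average at a vertex

Fix $z$. By (6), (7) and Lemma 6(ii), w.o.p. a proportion $\frac12+O(\eta_s)$ of the starred edges at $z$ belong to $X$. Averaging given $Y$, we find that w.o.p.
$$\text{the mean of }q_e(Y)\text{ over the starred edges at }z\text{ is }\tfrac12+O(\eta_s).\tag{8}$$
It therefore suffices to compare $q_{zu}$ with $q_{zv}$ when $zu$ and $zv$ are both starred.

### Step 2. The start of the path

Let $(t,s)=(\frac12,1)$, and suppose $zu,zv$ are starred. Let $M$ be the set of $w\in\Gamma_{uv}$ with $Y_{uw}=Y_{vw}={?}$. Condition on $Y$, on the sums $X_{uw}+X_{vw}$ for $w\in M\cup\{z\}$, and on all edges not appearing in these sums.

If $z$ is not private, then $X_{zu}=X_{zv}$. Otherwise, suppose $M$ has $m$ private vertices, and $u$ must receive $j$ of the $m+1$ private vertices of $M\cup\{z\}$. Giving $w\in M$ to $u$ rather than to $v$ multiplies the weight by $\lambda=x_u/x_v$. So the odds that $z$ goes to $u$ are
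$$\frac{\binom m{j-1}\lambda^{j-1}}{\binom mj\lambda^j}=\frac j{(m+1-j)\lambda}.$$
By (5) and (7), w.o.p. $j=(1+O(\eta))a_{uv}/4$ and $m+1-j=(1+O(\eta))a_{vu}/4$. By (5), the odds are then $1+O(\eta)$.

Averaging gives $q_{zu}-q_{zv}=O(\eta)$ w.o.p. Together with (8), this proves the proposition at $(\frac12,1)$.

### Step 3. Comparing two starred edges anywhere on the path

Put $k=s\sigma/32$ and $h=k/10$. Note that $k/\ell\ge1/(32\eta)$ is large and that $\eta_s^2=\ell/(32k)$.

The following quantity measures how well a view predicts its starred edges:
$$\kappa(y)=\max\ \mu_y\big(X|_I\text{ differs from }\zeta\text{ in fewer than }h\text{ places}\big).$$
The maximum is over all vertices $u,v$, all sets $I$ of at least $k$ edges that are starred in $y$ and meet $\{u,v\}$, and all $\zeta\in\{0,1\}^I$. It is zero if there is no such $I$.

We show that w.o.p., for all starred $zu$ and $zv$,
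$$|q_{zu}(Y)-q_{zv}(Y)|\le O(\eta_s)+n^2\kappa(Y).\tag{9}$$
Fix $z,u,v$, labelled so that $x_u\ge x_v$.

**Selecting stars symmetrically.** For $w\in\Gamma_{uv}\setminus\{z\}$ and $b\in\{0,1\}$, let $r_w^b$ be the smaller of the $\mathbb Q$-probabilities that $(Y_{uw},Y_{vw})$ equals $(*,b)$ and that it equals $(b,*)$. Write $p=p_{uw}$ and $p'=p_{vw}$, so that $p\ge p'$. By (6),
$$r^0_w\ge\tfrac s8\,p'(1-p)(1-p'),\qquad r_w^1\ge\tfrac s8\,p'(1-p)\,p.$$
Thus $r^0_w+r^1_w\ge\frac s8p'(1-p)$. By (5), some $b$ has $\sum_wr^b_w\ge k$.

The inequality $x_u\ge x_v$ is not used again. Complementing $X$ in $H$ and replacing each $x_w$ by $1/x_w$ preserves the setting and statement (9). So we may assume $b=0$.

Choose $r_w\in[0,r^0_w]$ with $\sum_wr_w=k$. If $w$ shows the pattern $(*,0)$ or $(0,*)$, select it, independently, with probability $r_w$ divided by the $\mathbb Q$-probability of that pattern. Define:

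* $M$, the set of selected vertices;
* $S\subseteq M$, the set of those $w$ whose star is on $uw$;
* $\xi_w$ for $w\in M$, the value in $X$ of the starred one of $uw,vw$.

Under $\mathbb Q$, each of the four outcomes for a selected $w$ (in $S$ or not, $\xi_w=0$ or $1$) has probability $r_w/2$. Put
$$m=\sum_{w\in M}\xi_w,\qquad T_S=\sum_{w\in S}\xi_w,\qquad j=T_S+X_{zu},\qquad\pi=\binom{m+1}j2^{-m-1}.$$
By (7), w.o.p. $|M|$, $m$ and $j$ are within $O(\sqrt{k\ell})$ of $2k$, $k$ and $k/2$ respectively. So w.o.p.
$$|M|\ge k\qquad\text{and}\qquad\pi\ge n^{-O(1)}.\tag{10}$$

**Forgetting the positions of the selected stars.** Let $\mathcal I$ record the following:

* the set $M$;
* the view $Y$ outside the edges $uw,vw$ with $w\in M$;
* the numbers $X_{zu}+X_{zv}$, $m$ and $j$.

The pair $(\mathcal I,S)$ determines $Y$. Let $\mathcal E$ be the event that $zu,zv$ are starred and $X_{zu}+X_{zv}=1$. Fix a value of $\mathcal I$ for which $\mathcal E$ holds.

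Form a graph $\tilde X$ from $X$ as follows. Delete the pairs $uw,vw$ for all $w\in M\cup\{z\}$. Then add a new vertex $o$, with $\tilde X_{ow}=\xi_w$ for $w\in M$.

Consider $\mathbb Q$ given $M$, the recorded part of $Y$, and $X_{zu}+X_{zv}=1$. Under this law $\tilde X$ has independent edges, $S$ is a uniform subset of $M$, and $X_{zu}$ is a fair bit. These three objects are independent. The remaining conditions, namely degree sequence $\mathbf d$ and the given values of $m$ and $j$, are equivalent to the following two.

1. The degrees of $\tilde X$ are $m$ at $o$, $d_u-j$ at $u$, $d_v-(m+1-j)$ at $v$, $d_z-1$ at $z$, and $d_w$ at every other vertex $w$.
2. $T_S+X_{zu}=j$.

Let $\nu$ be the law of $\tilde X$ given condition 1. It is a degree-conditioned law that **does not depend on $S$**. For every $\tilde X$ satisfying condition 1, condition 2 has probability exactly $\pi$.

Write $g_S=\nu(T_S\in\{j-1,j\})$. It follows that
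$$\mathbb P(S\mid\mathcal I)=2^{-|M|}\frac{g_S}{2\pi},\qquad\Psi:=\mathbb E[X_{zu}-X_{zv}\mid\mathcal I,S]=\frac{\nu(T_S=j-1)-\nu(T_S=j)}{g_S}.\tag{11}$$
Moreover, the law of $\tilde X$ given $(\mathcal I,S)$ is $\nu$ conditioned on $T_S\in\{j-1,j\}$.

**Smoothing.** Draw $\tilde X'$ from $\nu$, independently of everything else given $\mathcal I$. Let $\mathcal C$ be the event that $\tilde X$ and $\tilde X'$ differ on fewer than $h$ edges at $o$. Lemma 5 and the bound $|\Psi|\le1$ give, on $\mathcal E$,
$$|\Psi|\le\alpha+\mathbb P(\mathcal C\mid\mathcal I,S)+\min\{1,f(S)/g_S\}.\tag{12}$$

By (11), the last term has conditional expectation at most $3e^{-\alpha^2h/32}/(2\pi)$ given $\mathcal I$. Take $\alpha=C_1\eta_s$, so that $\alpha^2h=C_1^2\ell/320$. Choose $C_1$ large compared with the exponent in (10). Then the last term of (12), multiplied by $1_{\mathcal E}$, has negligible expectation.

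For the middle term, condition on $Y$ and $M$, and suppose $|M|\ge k$. The selection used only $Y$ and independent coins, so $X$ still has law $\mu_Y$. There are at most $n^2$ possible values of $(m,j)$, and each determines a law $\nu$. Draw a sample from each of these laws in advance, independently of $X$. For each sample, the probability that $\xi$ differs from its values at $o$ in fewer than $h$ places is at most $\kappa(Y)$. Hence
$$\mathbb P(\mathcal E\cap\mathcal C\mid Y)\le n^2\kappa(Y)+\mathbb P(|M|<k\mid Y).$$

When $zu$ and $zv$ are starred, $q_{zu}-q_{zv}=\mathbb E[1_{\mathcal E}\Psi\mid Y]$. Take conditional expectations in (12), and apply Markov's inequality to the two terms with negligible expectation. This proves (9).

### Step 4. A rough estimate bounds $\kappa$

Call a view $y$ *balanced* if $q_e(y)\in[\frac14,\frac34]$ for all its starred edges. Let $Y'$ be the view at a fixed earlier point of the path. We claim that w.o.p. the following implication holds:
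$$Y'\text{ is balanced and differs from }Y\text{ in at most one coordinate}\ \Longrightarrow\ \kappa(Y)\le n^{-3}.\tag{13}$$

For any $e$ and $a>0$, the probability that $\mu_{Y'}$ gives mass less than $a$ to the true value of $X_e$ is at most $2a$. So w.o.p. all these masses are at least $n^{-O(1)}$. Assume this and the hypothesis of (13).

Then $\mu_Y\le n^{O(1)}\mu_{Y'}$. Indeed, if the changed coordinate becomes $0$ or $1$, we are conditioning on the true value of one edge. If it changes from $?$ to $*$, we are changing the odds of one edge by a factor between $n^{-3}$ and $n^3$.

Fix $I$ and $\zeta$ as in the definition of $\kappa(Y)$. All but at most one edge of $I$ is starred in $Y'$. So under $\mu_{Y'}$, the Hamming distance between $X|_I$ and $\zeta$ has mean at least $(k-1)/4\ge2h$. Since $k/\ell$ is large, Lemma 4 shows that this distance is less than $h$ with $\mu_{Y'}$-probability at most $n^{-K'}$, for any prescribed $K'$. Taking $K'$ large enough to absorb the factor $n^{O(1)}$ proves (13).

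### Step 5. Induction along the path

Fix a target exponent $K$. Divide the path from $(\frac12,1)$ to $(t,s)$ into $L=\lceil n^{K+5}\rceil$ pieces of equal length. Given $X$, the coordinates of the view evolve independently, and each changes within a given piece with probability at most $2/L$. So, except with probability at most $4n^4/L$, at most one coordinate changes in each piece.

Apply Step 2 at the first division point, and (8), (9) and (13) at every later one, each with failure probability at most $n^{-2K-7}$. With probability at least $1-n^{-K}$, all of these conclusions hold together.

On that event, the first view is balanced. Suppose one view is balanced. By (13), the next has $\kappa\le n^{-3}$. By (8) and (9), all its starred edges have $q_e=\frac12+O(\eta_s)$. The implied constant does not depend on the step, and $\eta_s\le\sqrt\eta$ is small, so this view is also balanced. Induction proves Proposition 7. ∎

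## 5. Proof of Theorem 1

By taking $C$ large, we may assume that $\eta$ is as small as needed. Choose the integer $r$ with $\eta\le2^{-r}<2\eta$, and put $Y^i=Y^{1,2^{-i}}$ for $0\le i\le r$. These views contain no question marks.

Expose the symbols $Y^i_e$ one at a time, in rounds $i=0,\dots,r$, with a fixed order of the edges in each round. Let $\mathcal H$ denote the history just before $Y_e^i$ is exposed.

**Round 0.** Let $\omega$ be the odds of $X_e=1$ given all symbols of $Y^0$ except $Y^0_e$. If $Y^0_e=*$, then
$$\frac{q_e(Y^0)}{1-q_e(Y^0)}=\omega\,\frac{1-p_e}{p_e}.$$
Whatever the other symbols are, $Y^0_e=*$ has conditional probability at least $c_e/2\ge n^{-4}$. So Proposition 7 gives $\omega=(1+O(\eta))p_e/(1-p_e)$ w.o.p. Averaging gives $\mathbb P(X_e=1\mid\mathcal H)=p_e+O(\eta c_e)$. Therefore, w.o.p.,
$$\mathbb P(Y^0_e=1\mid\mathcal H)=p_e-\frac{c_e}2+O(\eta c_e),\qquad\mathbb P(Y^0_e\ne0\mid\mathcal H)=p_e+\frac{c_e}2+O(\eta c_e).\tag{14}$$

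**Round $i\ge1$.** Symbols $0$ and $1$ never change. A star remains a star with probability $\frac12$, independently of $X$ and the other exposed symbols. Otherwise it is replaced by $X_e$.

Suppose $Y^{i-1}_e=*$. Given all symbols of rounds $0,\dots,i$ except $Y^i_e$, the law of $X$ is $\mu_y$, where $y$ is $Y^i$ with coordinate $e$ set to $*$. With conditional probability $\frac12$ we have $Y^i=y$. So Proposition 7 gives $q_e(y)=\frac12+O(\eta2^{i/2})$ w.o.p. Averaging shows that w.o.p., if $Y^{i-1}_e=*$, then
$$\mathbb P(Y^i_e=1\mid\mathcal H)=\tfrac14+O(\eta2^{i/2}),\qquad\mathbb P(Y^i_e\ne0\mid\mathcal H)=\tfrac34+O(\eta2^{i/2}).\tag{15}$$

**The coupling.** Take independent uniform variables $U_{e,i}$ on $[0,1]$. Generate each symbol from its conditional law, using the thresholds $\mathbb P(Y^i_e=1\mid\mathcal H)$ and $\mathbb P(Y^i_e\ne0\mid\mathcal H)$. The symbol is $1$ if $U_{e,i}$ is below both thresholds, $*$ if it is between them, and $0$ if it is above both. After the last round, sample $X$ from its conditional law. Then $X$ has the correct distribution.

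Choose $C_2$ so that, with probability at least $1-n^{-K}$, all instances of (14) and (15) hold with implied constant $C_2$. Define a *lower* process using the same variables $U_{e,i}$ and deterministic thresholds:

* in round 0, the thresholds are $p_e\mp c_e/2-C_2\eta c_e$;
* in round $i\ge1$, symbols $0$ and $1$ are kept, and stars are updated with thresholds $\frac12\mp\frac14-C_2\eta2^{i/2}$.

Define an *upper* process in the same way, with $+C_2$ in place of $-C_2$. All thresholds lie in $[0,1]$, because $\eta2^{r/2}\le\sqrt\eta$ is small.

Order the symbols by $0<*<1$. When (14) and (15) hold, induction on the round shows that each true symbol lies between the lower and upper symbols. Let $G^-$ consist of the edges whose last lower symbol is $1$. Let $G^+$ consist of those whose last upper symbol is not $0$. Then $G^-\subseteq X\subseteq G^+$ with probability at least $1-n^{-K}$.

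Whether $e$ belongs to $G^\pm$ depends only on $U_{e,0},\dots,U_{e,r}$. So each of these graphs has independent edges. Furthermore,
$$\mathbb P(e\in G^-)=p_e-\frac{c_e}2-C_2\eta c_e+c_e\sum_{i=1}^r2^{1-i}\Big(\frac14-C_2\eta2^{i/2}\Big)=p_e-O(\eta c_e),$$
since $\sum_i2^{-i/2}$ converges and $2^{-r}<2\eta$. Symmetrically, $\mathbb P(e\in G^+)=p_e+O(\eta c_e)$.

By (4), for large $C$ we have $\mathbb P(e\in G^-)\ge W_e^-$ and $\mathbb P(e\in G^+)\le W_e^+$. Deleting edges from $G^-$ and adding edges to $G^+$ independently gives exactly $G(W^-)$ and $G(W^+)$. The last assertion of the theorem is (4). ∎

## 6. Explicit degree sequences

### Proof of Theorem 2(a)

We may assume $\delta\ge6/\gamma$. Fix $u\ne v$, and write $A=A_{uv}$ and $D=\|\mathbf d\|_1$.

In a realisation with $A\le\gamma\delta/2$, choose $w\in N(u)\cap N(v)$. There are at least $\delta-1-A\ge\delta/2$ choices. Next choose an oriented edge $(w',y)$ with $w'\notin N[u]\cup N[v]$ and $y\notin N[w]$.

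For $m\ge\Delta$, any set of at most $m$ vertices has degree sum at most $Jm/\Delta$. The two forbidden sets have sizes at most $\Delta+A+2$ and $\Delta+1$. So the number of choices for $(w',y)$ is at least
$$D-J\Big(2+\frac{A+3}\Delta\Big)\ge D-(2+\gamma)J\ge\gamma D.$$

Replace the edges $uw,w'y$ by $uw',wy$. This gives another realisation, in which $w'\in N(u)\setminus N[v]$, $w\in N(v)$ and $y\in N(w)$. So each realisation arises in at most $AJ$ ways, with $A$ evaluated at that realisation.

Let $q=\mathbb P(A\le\gamma\delta/2)$. Double counting gives $q\gamma\delta D/2\le Ja_{uv}\le Da_{uv}/2$. Therefore
$$a_{uv}\ge\gamma\delta\max\{q,(1-q)/2\}\ge\gamma\delta/3.\qquad∎$$

### Proof of Theorem 2(b)

Let $k\to\infty$ and $r=\lfloor\sqrt k\rfloor$. Take a clique $S$ of size $k$ and an independent set $T$ of size $k^2$. Join each vertex of $T$ to $r$ vertices of $S$, so that each vertex of $S$ gets $rk$ neighbours in $T$. Delete one edge inside $S$, and let $\mathbf d$ be the resulting degree sequence. Then $\delta=r\sim n^{1/4}$, $J\sim rk^2$ and $\|\mathbf d\|_1\sim2rk^2$.

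Comparing the degree sums of $S$ and $T$ shows that every realisation satisfies
$$\tbinom k2-e(S)+e(T)=1.$$
In particular $e(T)\le1$.

If $e(T)=0$, there is one non-edge $ss'$ in $S$. Choose distinct $t,t'\in T$ adjacent to $s,s'$ respectively, and replace $st,s't'$ by $ss',tt'$. There are at least $rk(rk-1)$ ways to do this, and each realisation arises in at most $k^2$ ways. So $\mathbb P(e(T)=1)\to1$.

By symmetry, the pairs inside $T$ all have the same $W_e$, and these values sum to $1-o(1)$. The number of edges of $G(cW)$ inside $T$ is thus asymptotically Poisson with mean $c$. With probability bounded away from zero it is at least two, and then no realisation contains $G(cW)$. ∎

### Proof of Theorem 3(a) and (c)

For $H=K_n$, double counting gives
$$\sum_{u\ne v}a_{uv}=\sum_wd_w(n-1-d_w).\tag{16}$$
In the regular case all $a_{uv}$ are equal and $W_e=d/(n-1)$. This gives the value of $\sigma$, and Theorem 1 gives the sandwich.

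For optimality, recall that when $p(1-p)n\gg\log n$, the maximum and minimum degrees of $G(n,p)$ both differ from $(n-1)p$ by $\Omega(\sqrt{p(1-p)n\log n})$ with high probability (see [B, Chapter 3]). The lower graph must have maximum degree at most $d$, and the upper graph must have minimum degree at least $d$. This proves (a).

In the biregular case, the same count gives $a_{uv}=p(1-p)n_2n_1/(n_1-1)$ for $u,v$ in the first part, and symmetrically in the second. This proves (c). ∎

### Proof of Theorem 3(b)

Let $d\gg\log n$, and let all degrees be $d+o(\min(d,n-d))$.

*Case 1: $n-d>\ell^2$.* Let $u,u',v$ be distinct, and use a trade on $u,u'$. The absolute values of the conditional expectations of $X_{uw}-X_{u'w}$ sum to $|d_u-d_{u'}|$. The edges $vw$ with $w\notin\{u,u'\}$ are fixed. Hence
$$|a_{uv}-a_{u'v}|\le\Delta-\delta+1,\qquad|a_{vu}-a_{vu'}|\le\Delta-\delta+1.$$
So any two of the $a_{uv}$ differ by at most $3(\Delta-\delta+1)$. By (16), they are all $(1+o(1))d(n-d)/n$, and $\sigma\gg\log n$.

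By (5), the $x_v$ are asymptotically equal. So are the $W_e$, which must therefore be $(1+o(1))d/n$. Theorem 1 now gives the required sandwich.

*Case 2: $n-d\le\ell^2$.* This range is also treated in [GIM0, Theorem 1.5(c)]; we include a short proof. The upper graph may be complete. It suffices to embed the complement $\bar X$ in $G(n,2\theta)$ for each fixed $\theta\in(0,\frac12)$, and then let $\theta\to0$ slowly. Either $\bar X$ is empty, and there is nothing to prove, or all its degrees lie in $[1,2\ell^2]$.

Let $Y$ be the union of $\bar X$ and an independent $G(n,\theta)$, and fix $e=uv$. By Chernoff's inequality, with probability $1-e^{-\Omega(n)}$ both of the following hold:

* $Y-e$ has minimum degree at least $\theta n/2$;
* for all vertex sets $B,B'$ of size at least $n/\ell^3$, at least $\theta|B||B'|/4$ pairs in $B\times B'$ are edges of $Y-e$.

Condition on such a $Y-e$. The possible values of $\bar X$ are the realisations $F\subseteq Y+e$ of its degree sequence. Their probabilities agree up to a factor $1/\theta$.

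Suppose $e\in F$. At least $n/\ell^3$ vertices $b$ are reached by a path $uab$ with $ua\in Y\setminus F$ and $ab\in F$. The same holds for paths $va'b'$ from $v$. Discard the $O(n\ell^4)$ pairs $(b,b')$ that meet $\{u,v\}$ or are within distance two in $F$. There remain $\Omega(n^2/\ell^6)$ six-cycles $uabb'a'v$ alternating between $Y\setminus F$ and $F$.

Switching along such a cycle gives a realisation avoiding $e$, and each realisation arises in $O(n\ell^6)$ ways. Thus $\mathbb P(e\in\bar X\mid Y-e)=o(1)$, and so $\mathbb P(e\in Y\mid Y-e)=\theta+o(1)$.

Now expose $Y$ one pair at a time. By Markov's inequality and a union bound, with high probability every conditional edge probability is at most $2\theta$. Using the same uniform variables for $Y$ and $G(n,2\theta)$ gives $\bar X\subseteq Y\subseteq G(n,2\theta)$ with high probability. ∎

## References

[B] B. Bollobás, *Random Graphs*, 2nd ed., Cambridge University Press, 2001.

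[BH] A. Barvinok and J. A. Hartigan, The number of graphs and a random graph with a given degree sequence, *Random Structures Algorithms* 42 (2013).

[BIM] N. Behague, D. Il'kovič and R. Montgomery, A proof of the Kim–Vu sandwich conjecture, arXiv:2510.20765.

[CDS] S. Chatterjee, P. Diaconis and A. Sly, Random graphs with a given degree sequence, *Ann. Appl. Probab.* 21 (2011).

[DFRS] A. Dudek, A. Frieze, A. Ruciński and M. Šileikis, Embedding the Erdős–Rényi hypergraph into the random regular hypergraph and Hamiltonicity, *J. Combin. Theory Ser. B* 122 (2017).

[GIM0] P. Gao, M. Isaev and B. D. McKay, Sandwiching random regular graphs between binomial random graphs, *Proc. SODA* 2020; arXiv:1906.02886.

[GIM1] P. Gao, M. Isaev and B. D. McKay, Sandwiching dense random regular graphs between binomial random graphs, *Probab. Theory Related Fields* 184 (2022).

[GIM2] P. Gao, M. Isaev and B. D. McKay, Kim–Vu's sandwich conjecture is true for $d\gg\log^4n$, arXiv:2011.09449.

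[GO] P. Gao and Y. Ohapkin, Embedding theorems for random graphs with specified degrees, *Combin. Probab. Comput.*, published online 2024; arXiv:2302.09729.

[IM] M. Isaev and B. D. McKay, Complex martingales and asymptotic enumeration, *Random Structures Algorithms* 52 (2018); arXiv:1604.08305.

[KRRS] T. Klimošová, C. Reiher, A. Ruciński and M. Šileikis, Sandwiching biregular random graphs, *Combin. Probab. Comput.* 32 (2023); arXiv:2010.15751.

[KTV] R. Kannan, P. Tetali and S. Vempala, Simple Markov-chain algorithms for generating bipartite graphs and tournaments, *Random Structures Algorithms* 14 (1999).

[KV] J. H. Kim and V. H. Vu, Sandwiching random graphs: universality between random graph models, *Adv. Math.* 188 (2004).

[McQ] C. McQuillan, Approximating Holant problems by winding, arXiv:1301.2880.

[Me] B. Mehrdad, Graphs versus loopless digraphs with a given degree sequence, and convergence of uniformly random graphs at every density, arXiv:2611.02191.

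[V] N. D. Verhelst, An efficient MCMC algorithm to sample binary matrices with fixed marginals, *Psychometrika* 73 (2008).
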